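\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{bthm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}
\newtheorem{notation}[lemma]{Notation}
\numberwithin{equation}{section}
\def\P{\mathbb P}
\def\O{\mathcal O}
\def\I{\mathcal I}
\def\H{\mathcal H}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\reg}{reg}

\title{On hypersurfaces singular along a general curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the hypersurfaces having multiplicity at least $m$ along a general Brill--Noether curve of degree $d$ and genus $g$ in $\P^r$. For every $r\ge3$ and every $m$, we prove that they form a linear system of the expected dimension in each degree, with at most finitely many exceptional pairs $(d,g)$.
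\end{abstract}

\maketitle

\section{Introduction}

Let $C\subset\P^r$, $r\ge3$, be a smooth complex curve of degree $d$ and genus $g$, and let $mC$ be the subscheme defined by $\I_C^m$. Its homogeneous ideal is the symbolic power $I_C^{(m)}$, which consists of the forms of multiplicity at least $m$ along $C$. Filtering $\O_{mC}$ by symmetric powers of the conormal bundle gives the Hilbert polynomial
$$\Phi(k)=\binom{m+r-2}{r-1}(kd+1-g)-\binom{m+r-2}{r}\big((r+1)d+2g-2\big).$$
When $\rho=(r+1)d-rg-r(r+1)\ge0$, the nondegenerate curves with general moduli belong to a single component of the Hilbert scheme, whose general member is called a general Brill--Noether curve. We ask for the Hilbert function of $I_C^{(m)}$ for such a curve.

For $m=1$ this is the subject of the Maximal Rank Conjecture, proved by Larson \cite{l1} after work of Hirschowitz \cite{hi}, Ballico and Ellia \cite{be} and others. For general points, Alexander and Hirschowitz \cite{ah} showed that maximal rank holds with any fixed multiplicity, once there are enough points.

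Much less is known about multiple curves. There are results on one multiple line, or some double lines, together with reduced lines \cite{al,bd,ba}. There are vanishing theorems for $\I_C^2$ in special embeddings, such as the canonical one \cite{wa,abs}, where $r$ grows with the degree. The theorem of Bertram, Ein and Lazarsfeld \cite{bel} applies to all powers, but for curves of large degree it starts well above the expected initial degree. To our knowledge, the question was open for curves of unbounded degree in a fixed $\P^r$, even for $m=2$ and $g=0$.

We prove the analogue for curves of the theorem of Alexander and Hirschowitz, in the whole Brill--Noether range.

\begin{bthm}\label{main}
Fix $r\ge3$ and $m\ge1$. For all but finitely many pairs $(d,g)$ with $\rho\ge0$, a general Brill--Noether curve $C\subset\P^r$ of degree $d$ and genus $g$ has the following property: for every $k$, the restriction map
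$$H^0(\O_{\P^r}(k))\to H^0(\O_{mC}(k))$$
is injective or surjective.
\end{bthm}

More precisely, we have

\begin{bthm}\label{hilb}
Fix $r\ge3$ and $m\ge2$. For all but finitely many $(d,g)$, with $C$ as above, $(I_C^{(m)})_k=0$ for $k<5m$ and
$$\dim (I_C^{(m)})_k=\max\Big\{0,\binom{k+r}{r}-\Phi(k)\Big\}\quad\hbox{for }k\ge5m.$$
If $\alpha$ is the initial degree of $I_C^{(m)}$, then its Castelnuovo--Mumford regularity is $\alpha$ when $\Phi(\alpha-1)=\binom{\alpha-1+r}{r}$, and $\alpha+1$ otherwise.
\end{bthm}

Unlike for $m=1$, exceptions do occur. A rational quartic in $\P^3$ lies on a quadric, whose square contains $2C$, although $\Phi(4)=37>35$. We do not list the exceptions, and we make no attempt to bound them explicitly.

The proof goes as follows. We first find the regularity and the initial degree of $mC$ up to a factor $1+o(1)$ (Proposition \ref{asym}). We then use Hirschowitz's m\'ethode d'Horace, moving part of $C$ into a hyperplane, or into a quadric when $r=3$. A version for curves of the differential lemma of \cite{ah} (Lemma \ref{diff}) lets us change the size of the trace by one unit at a time, so that no condition is wasted. The traces are handled by Lemma \ref{exact}, which for $r\ge4$ does not require the hyperplane section of $C$ to be general. The Euler characteristic stays constant while the degree drops. If it is large in absolute value, we eventually reach the range of Proposition \ref{asym}. If it is small, we first make it large by setting aside the general points left behind by colliding curves. The idea of producing free points during the induction also comes from \cite{ah}.

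\section{Notation}

We work over $\mathbb C$. We fix $r\ge3$ and, in view of \cite{l1}, $m\ge2$. All asymptotic estimates are uniform in $g$.

\begin{notation}\hfill
\begin{itemize}
\item $n=r-1$, and $\mu=\binom{m+n-1}{n}$ is the length of an $m$-fold point in dimension $n$.
\item $\Sigma=\{z=0\}$ is a hyperplane if $r\ge4$ and a smooth quadric if $r=3$. Its degree is $\sigma$.
\item $\Res X$ is the scheme with ideal $\I_X:z$.
\item $h(X,k)=h^0(\I_X(k))$ and $\chi(X,k)=\chi(\I_X(k))$. For $T\subset\Sigma$ we define $h_\Sigma(T,k)$ and $\chi_\Sigma(T,k)$ in the same way using $\I_{T/\Sigma}$.
\item $\reg X$ is the regularity of $\I_X$.
\item $V(-Z)$ is the subspace of a linear system $V$ vanishing on $Z$.
\end{itemize}
\end{notation}

If $Y$ is a nodal curve, the sheaves $\I_Y^i/\I_Y^{i+1}$ are locally free on $Y$. Hence $mY$ varies flatly with $Y$, and it is the union of the $m$-th multiples of the components. We will use the sequence
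\begin{equation}\label{res}
0\to\I_{\Res X}(k-\sigma)\to\I_X(k)\to\I_{X\cap\Sigma/\Sigma}(k)\to0
\end{equation}
and the inequality
\begin{equation}\label{sid}
\reg(X\cup Y)\le\reg X+\reg Y\quad\hbox{if $X\cap Y$ is finite.}
\end{equation}
The latter holds for $\I_X\I_Y$ by \cite[Thm.~1.8]{si}, and this ideal has finite colength in $\I_{X\cup Y}$.

\section{General facts about linear systems}

The first lemma is a form of the stationarity argument of \AA dlandsvik \cite{ad}, Nenashev \cite{ne}, and Blomenhofer and Casarotti \cite{bc}.

\begin{lemma}\label{stat}
Let $W$ be a vector bundle of rank $w\ge1$ on an irreducible variety $S$ and let $V\subset H^0(W)$ be finite dimensional. Assume that every subspace of $V$ that does not generate $W$ at the generic point has dimension at most $b$. Let $V_t\subset V$ be the subspace vanishing at $t$ general points. Then
$$\dim V_t\le\max\{w^2,\dim V-tw\}\ \hbox{ if }t\ge b,\qquad \dim V_t\le\max\{w^2+bw,\dim V-tw\}\ \hbox{ for all }t.$$
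If a group acts compatibly on $S,W,V$, the assumption is needed only for invariant subspaces.
\end{lemma}

\begin{proof}
Let $\tau,\tau_1,\tau_2,\ldots$ be general points, let $I(\tau_1,\ldots,\tau_i;\tau)$ be the image of $V_i$ in the fiber $W_\tau$, and let $a_i$ be its dimension. The $a_i$ are nonincreasing. Let $t\ge b$. If $t=0$ or $a_{t-1}=w$, then $\dim V_t=\dim V-tw$. Otherwise $a_i=a_{i+1}<w$ for some $i<t+w$. Then
$$I(\tau_1,\ldots,\tau_i;\tau)=I(\tau_1,\ldots,\tau_{i+1};\tau)=I(\tau_2,\ldots,\tau_{i+1};\tau).$$
By symmetry this is a proper subspace $I_\tau\subset W_\tau$ depending only on $\tau$. The space
$$V'=\{v\in V: v(\tau)\in I_\tau\hbox{ for general }\tau\}$$
is invariant, does not depend on the $\tau_j$, contains $V_i$, and has dimension at most $b$. A general point imposes at least one condition on any nonzero subspace. Hence $V_{t+w}=V'_{t+w}=0$ and $\dim V_t\le w^2$. For $t<b$ use $\dim V_t\le\dim V_b+(b-t)w$.
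\end{proof}

\begin{lemma}\label{transl}
Let $N\ge3$ and fix finitely many irreducible flat families of one-dimensional subschemes of $\P^N$, invariant under projectivities. Let $Y$ be a general union of members of these families, of degree $e$. As $e\to\infty$, both $\reg Y$ and the least degree of a hypersurface containing $Y$ are $(1+o(1))(N!\,e)^{1/(N-1)}$.
\end{lemma}

\begin{proof}
Fix a small $\eta>0$ and let $t=\lceil\eta e\rceil$. If $Y$ has $x_i$ members from the $i$-th family, let $Y^+$ and $Y^-$ be general unions with $\lceil x_i/t\rceil$ and $\lfloor x_i/t\rfloor$ such members. They belong to finitely many families, and $t\deg Y^\pm=(1+O(\eta))e$. Moreover $Y$ contains $t$ general copies of $Y^-$, and is a union of connected components of $t$ general copies of $Y^+$.

For $l\gg0$ we have $H^1(\O_{Y^\pm}(l-1))=0$, and the irreducible representation $H^0(\O_{\P^N}(l))$ surjects onto $H^0(\O_{Y^\pm}(l))$, which has dimension $w=l\deg Y^\pm+O(1)$. So Lemma \ref{stat} applies with $b=0$. If $\binom{l+N}{N}-tw\ge w^2$, then $t$ copies impose independent conditions. If $tw\ge\binom{l+N}{N}$, they lie on at most $w^2=O(l^2)$ independent forms of degree $l$. In that case they lie on no form of degree at most $(1-\eta)l$, since such a form has too many multiples. Now let $\eta\to0$.
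\end{proof}

\begin{defi}
A {\it family of clusters} in $\mathbb A^n$ is an irreducible variety $S$ with dominant maps $p_1,\ldots,p_a:S\to\mathbb A^n$, $a\le r$, such that for $i\ne j$ some derivation of $\mathbb C(S)$ kills the coordinates of $p_j$ but not all those of $p_i$. Its members are the sets $\{p_1(\tau),\ldots,p_a(\tau)\}$. Single points form such a family.
\end{defi}

\begin{lemma}\label{window}
There is a constant $c$ with the following property. Let $V$ be a space of polynomials of degree at most $k$ on $\mathbb A^n$, where $k\ge1$. Let $P$ be a general union of single points and of members of one family of clusters, with $|P|\ge ck^{n-1}$. Set $x=\dim V-\mu|P|$. If $|x|\ge c$, then
\begin{equation}\label{mr}
\dim V(-mP)=\max\{0,x\}.
\end{equation}
In particular $\reg(mP)=O(|P|^{1/n})$ for all such sets $P$.
\end{lemma}

\begin{proof}
Let $W$ be the sum of the pullbacks by the $p_j$ of the bundle of $(m-1)$-jets. We claim that Lemma \ref{stat} applies with $b=O(k^{n-1})$. If $V'$ does not generate $W$ generically, there is a nontrivial relation
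$$\sum_j(D_jF)(p_j)=0\quad\hbox{for all }F\in V',$$
where $D_j\in K[\partial_1,\ldots,\partial_n]$ has order less than $m$ and $K=\mathbb C(S)$. We eliminate terms by Abel's method. A derivation $\xi$ of $K$ gives a new relation, with $D_j$ replaced by $\xi(D_j)+(\xi(p_j)\cdot\partial)D_j$. Suppose that $D_i,D_j\ne0$ with $i\neq j$, and choose $\xi$ with $\xi(p_j)=0\ne\xi(p_i)$. When $\xi$ is iterated, the order of the $j$-th operator does not increase, while that of the $i$-th increases strictly. So a $K$-linear combination of boundedly many iterates has zero $j$-th operator and nonzero $i$-th operator. Operators that were zero remain zero.

We end with a relation $(DF)(p_i)=0$, where $D\ne0$ has bounded order $o$. A local analytic section of $p_i$ turns it into a differential equation satisfied by $V'$. At a general point, the symbol of this equation kills the lowest Taylor term of every $F\in V'$. A nonzero homogeneous operator of order $o$ with constant coefficients maps the forms of degree $l$ onto those of degree $l-o$. Thus $\dim V'\le\binom{k+n}{n}-\binom{k-o+n}{n}$ for $k\ge o$, and the claim follows.

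Apply the second inequality of Lemma \ref{stat} to the less numerous kind of cluster in $P$, and then the first inequality to the other kind. For $c$ large we get $\dim V(-mP)\le\max\{(r\mu)^2,x\}$. This settles the case $x\ge c$. If $x\le-c$, apply the same bound with $(r\mu)^2$ clusters set aside, and then impose these one at a time. For the last assertion take for $V$ all polynomials of a suitable degree.
\end{proof}

To remove the restriction on $x$ we use two results of Alexander and Hirschowitz. Let $\Lambda\subset\P^n$ be a hyperplane.
\begin{itemize}
\item[(AH1)] \cite[Thm.~1.1]{ah} For $l\gg0$, any general union of fat points of $\Lambda$ of multiplicities at most $m$ has maximal rank in degree $l$.
\item[(AH2)] \cite[Lemma 2.3]{ah} Let $Z\subset\P^n$ be a finite scheme with $e=h^0(\O_\Lambda(l))-\deg(Z\cap\Lambda)\ge0$. Let $p_i\in\P^n$ and $q_i\in\Lambda$, $1\le i\le e$, be general. Assume that no nonzero form of degree $l$ on $\Lambda$ vanishes on $(Z\cap\Lambda)\cup\{q_1,\ldots,q_e\}$, and that no nonzero form of degree $l-1$ vanishes on $\Res_\Lambda Z\cup\bigcup_i(mq_i\cap(m-1)\Lambda)$. Then no nonzero form of degree $l$ vanishes on $Z\cup\bigcup_i mp_i$.
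\end{itemize}
The following extension of (AH1) is indicated in a remark in \cite[\S7]{ah}. We include a proof.

\begin{lemma}\label{fixed}
Let $Z_0\subset\P^n$ be a finite scheme. For $l\gg0$, a union of $Z_0$ and general $m$-fold points, of total length at least $\binom{l+n}{n}$, lies on no hypersurface of degree $l$.
\end{lemma}

\begin{proof}
By Lemma \ref{window} we may assume that the length exceeds the number of forms by less than $c$. Perform the following step $m-1$ times. Specialize to $\Lambda$ as many $m$-fold points as possible without the trace exceeding the number of forms on $\Lambda$, and pass to the residual scheme by (AH2). The condition on the trace holds by (AH1), the number $e$ is bounded, and the excess does not change.

Residuation multiplies the length of the trace of a fat point by at most $1-1/m$. So after each step the trace fills at most a fraction $1-1/m+o(1)$ of the forms on $\Lambda$, and the next step is possible.

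At the end, the points specialized in the first step have become reduced general points of $\Lambda$. Remove $2c$ of them and call the remaining scheme $X$. Let $Z$ be the union of $Z_0$ and the part of $X$ supported on $\Lambda$. By (AH1) and repeated residuation, $Z$ and $\Res_\Lambda Z$ impose independent conditions in degrees $l-m+1$ and $l-m$ respectively. Lemma \ref{window} now gives $h^0(\I_X(l-m+1))\le2c$ and $h^0(\I_{\Res_\Lambda X}(l-m))=0$. So the first space restricts injectively to $\Lambda$, and the $2c$ points cut it down to zero.
\end{proof}

\begin{lemma}\label{exact}
There are constants $s,u$ such that \eqref{mr} holds for every $x$, provided that $V$ separates $s$-jets at a general point, $P$ includes $u$ single points, and $|P|\ge ck^{n-1}+u$.
\end{lemma}

\begin{proof}
Take $s$ large and $u=\binom{s+n}{n}$. We may assume $|x|<c$. Choose $0\le u'\le u$ with
$$x+u'\mu=\binom{s+n}{n}-\delta,\qquad c\le\delta<c+\mu.$$
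Let $P_1$ be $P$ without $u'$ single points, let $V_1=V(-mP_1)$ and let $p$ be a general point. Applying Lemma \ref{window} to $V$, $V(-sp)$ and $V(-(s+1)p)$, we get
$$\dim V_1=\binom{s+n}{n}-\delta,\qquad\dim V_1(-sp)=\binom{s+n-1}{n-1}-\delta,\qquad V_1(-(s+1)p)=0.$$
So homotheties centered at $p$ degenerate $V_1$ to the sum of all polynomials of degree less than $s$ and a space $U$ of forms of degree $s$, of codimension $\delta$.

Using $GL_n$, degenerate further so that $U$ is Borel fixed. Then $U$ is spanned by monomials. The missing ones are $y^\alpha y_n^{s-|\alpha|}$, where $y^\alpha$ runs through a set of $\delta$ monomials in $y_1,\ldots,y_{n-1}$ that is closed under division. Hence the limit of $V_1$ is $H^0(\P^n,\I_{Z_0}(s))$ for a monomial scheme $Z_0$ of length $\delta$ in the hyperplane at infinity.

Add $\max\{0,x\}$ fixed points to $Z_0$. The schemes so obtained belong to a finite list independent of $s$, so we may assume that Lemma \ref{fixed} applies to them in degree $s$. Thus $u'$ general $m$-fold points cut the limit space down to dimension at most $\max\{0,x\}$. By semicontinuity the same holds for $V_1$.
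\end{proof}

\section{Generalities on Brill--Noether curves}

Let $\H(d,g)$ be the component of the Hilbert scheme described in the introduction. A {\it BN curve} is a nodal curve belonging to it. A general one has $H^1(T_{\P^r}|_C)=0$ by the Gieseker--Petri theorem. Conversely, a connected nondegenerate nodal curve with this vanishing is a smooth point of the Hilbert scheme, and its embedding extends to all its abstract deformations. So it is a BN curve. Constructions like those in the next three lemmas go back to Sernesi \cite{se}; see also \cite{l3}.

\begin{lemma}\label{glue}
Let $X$ be a BN curve and let $Y$ be a smooth connected curve with $H^1(T_{\P^r}|_Y)=0$. Assume that $X\cup Y$ is nodal and that $\Gamma=X\cap Y$ is a nonempty set of at most $r+2$ points in linearly general position. Then $X\cup Y$ is a BN curve. If $H^1(T_{\P^r}|_X)=0$, then $H^1(T_{\P^r}|_{X\cup Y})=0$.
\end{lemma}

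\begin{proof}
Vector fields on $\P^r$ take arbitrary values on $\Gamma$, so $H^1(T_{\P^r}|_Y(-\Gamma))=0$. This gives the second assertion. For the first, deform $(X,\Gamma)$ until $X$ is general, carrying $Y$ along by projectivities.
\end{proof}

A rational normal curve has normal bundle $\O_{\P^1}(r+2)^{\oplus n}$. So a general one through at most $r+2$ points in linearly general position meets a given curve nowhere else and is not tangent to it. By Lemma \ref{glue}, $\H(d,g)$ therefore contains the following {\it standard curves}. Take a general BN curve $C_0$ of suitable degree and genus, both bounded. Attach to it $\lfloor\rho/(r+1)\rfloor$ general $1$-secant lines and $\lfloor g/(r+1)\rfloor$ general $(r+2)$-secant rational normal curves. We call the attached curves {\it branches}.

\begin{lemma}\label{points}
Let $d\gg0$ and $a\le d/2r$. Let $\mathrm{ev}$ be the evaluation map from the variety of $a$-pointed BN curves in $\H(d,g)$ to $(\P^r)^a$.
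\begin{itemize}
\item[(i)] The map $\mathrm{ev}$ is dominant with irreducible general fiber. A general member of that fiber meets a prescribed curve at most at the marked points, and is not tangent to it.
\item[(ii)] For $C$ general, any $a$ points of $C\cap\Sigma$ are general in $\Sigma$, and $\mathrm{ev}$ is smooth at the corresponding pointed curve. If $r=3$, all $2d$ points of $C\cap\Sigma$ are general.
\item[(iii)] If $r\ge4$, the sections by $\Sigma$ of the $(r+2)$-secant rational normal curves of $C_0$ form a family of clusters.
\end{itemize}
\end{lemma}

\begin{proof}
There are more than $a$ branches. Once its points on $C_0$ are fixed, a branch passes through a general point of $\P^r$, or of $\Sigma$, in exactly one way. This gives a rational section of $\mathrm{ev}$ through smooth points, so the generic fiber is geometrically irreducible. If $C_0$ is moved by a general projectivity, each marked branch is general among the lines or rational normal curves through its marked point. This proves (i).

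The same construction gives the first assertion of (ii). By generic smoothness, $H^0(N_C)$ then surjects onto the sum of the fibers at the $a$ points, so $\mathrm{ev}$ is smooth. The assertion for $r=3$ is Larson's theorem \cite[Thm.~1.4]{l2}, which holds whenever $d\ge9$.

For (iii), let $S$ be a dominating component of the variety of data $(q_1,\ldots,q_{r+2},R,p_1,\ldots,p_r)$, where $q_i\in C_0\cap R$ and $R\cap\Sigma=\{p_1,\ldots,p_r\}$. Since $r+3$ points determine $R$, the map $(q_1,\ldots,q_{r+2},p_j):S\to C_0^{r+2}\times\Sigma$ is dominant and generically finite. Take a derivation that moves $q_{r+2}$ and kills $q_1,\ldots,q_{r+1},p_j$. If it killed $p_i$ for some $i\ne j$, it would fix $R$, hence also $q_{r+2}\in R\cap C_0$, a contradiction.
\end{proof}

\begin{lemma}\label{glue2}
Let $C$ be a smooth BN curve of degree $d\gg0$. Let $Y_1,\ldots,Y_l$ be disjoint trees of smooth rational curves whose union with $C$ is nodal and has $\rho\ge0$. Assume that $\Gamma=C\cap\bigcup Y_i$ has at most $d/4r$ points and that $\mathrm{ev}$ is smooth at $(C,\Gamma)$. Assume also that each $Y_i$ either meets $C$ once, or has degree $jr$ for some $j$ and meets $C$ in $a$ points with $1\le a\le j(r+2)+1$. Then the union is a BN curve.
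\end{lemma}

\begin{proof}
Since $C$ can follow $\Gamma$, we may deform the $Y_i$ to general smooth pointed rational curves. Their own evaluation maps are dominant, as the chains below show. So each $Y_i$ can now follow any small deformation of its marked points. Attach them one at a time, starting with those that do not decrease $\rho$. Then $\rho\ge0$ at every stage.

By Lemma \ref{glue}, it remains to treat the attachment of a curve $Y$ of degree $jr$ to a BN curve $X$ at $a$ points. Write $(d,g)$ for the invariants of $X$. After deforming, the $a$ points are general in $\P^r$. By Lemma \ref{points}(i), the pairs $(X,Y)$ through the same $a$ general points form an irreducible family, even if $Y$ is allowed to be a tree. So one example suffices.

Put $i=\max\{0,a-j(r+1)-1\}\le j$. The hypothesis on the union gives $\rho(X)\ge ir$. Hence there is a general BN curve $X''$ of degree $d-ir$ and genus $\max\{0,g-ir\}$. Attach to it successively a chain $Y=R_1\cup\cdots\cup R_j$ of rational normal curves, each at no more than $r+2$ general points, so that $Y$ meets $X''$ in $a-i$ points. For $1\le\nu\le i$, attach a rational normal curve $R'_\nu$ at a general point of $R_\nu$ and at between $1$ and $r+1$ general points of $X''$. Choose these numbers so that $X=X''\cup\bigcup R'_\nu$ has genus $g$.

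By Lemma \ref{glue}, both $X$ and $X\cup Y$ are BN curves. The $a$ points of $X\cap Y$ are general, by Lemma \ref{points}(i) and because each $R_\nu$ sweeps out $\P^r$.
\end{proof}

\begin{prop}\label{asym}
For a general BN curve $C$ of degree $d\to\infty$, both $\reg(mC)$ and the initial degree of $I_C^{(m)}$ are $(1+o(1))\kappa(d)$, where $\kappa(d)=(r!\,\mu d)^{1/n}$.
\end{prop}

\begin{proof}
Fix $j\ge1$ and set
$$t=\Big\lfloor\frac{d}{jr+2r(r+2)}\Big\rfloor,\qquad d'=d-tjr,\qquad g'=\max\{0,g-tj(r+1)\}.$$
Write $g-g'=\gamma_1+\cdots+\gamma_t$ with $0\le\gamma_i\le j(r+1)$. Take independent general BN curves $Y_i$ of degree $jr$ and genus $\max\{0,\gamma_i-r-1\}$, with $\min\{\gamma_i+1,r+2\}$ general points on each. By Lemma \ref{points}(i), a general $C'\in\H(d',g')$ can be attached at all these points. By Lemma \ref{glue}, the union lies in $\H(d,g)$.

Lemma \ref{transl} applied to $\bigcup mY_i$ gives the lower bound for the initial degree, on letting $j\to\infty$. Let $f(d)$ be the maximum over $g$ of $\reg(mC)$. The same lemma and \eqref{sid} give
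$$f(d)\le f(d')+(1+o(1))\kappa(d).$$
Since $d'/d\to(2r+4)/(j+2r+4)<1$, the number $L=\limsup f/\kappa$ is finite and satisfies $L\le1+L\big(\frac{2r+4}{j+2r+4}\big)^{1/n}$. Letting $j\to\infty$ gives $L\le1$.
\end{proof}

\section{A differential lemma for multiple curves}

Consider analytic coordinates $(x_1,\ldots,x_{r-2},y,z)$ with $\Sigma=\{z=0\}$. A monomial scheme is described by its {\it height} $H$. This function assigns to a monomial $M$ in $x,y$ the least $l\le\infty$ such that $Mz^l$ lies in the ideal. Unions correspond to maxima of heights, the residual scheme has height $\max\{H-1,0\}$, and the trace on $\Sigma$ is given by the set $\{H>0\}$.

Let $D\subset\Sigma$ be a smooth curve, possibly disconnected, and let $D_t$ be a deformation of it. The velocity of $D_t$ normal to $\Sigma$ is a section of $\O_D(\sigma)$. We assume that its zero scheme is a reduced divisor $\Delta$.

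Let $Y_t$ be the disjoint union of a constant scheme and of the $m$-th multiple of a moving smooth curve, possibly empty, transverse to $\Sigma$. We assume that $Y_0\cap\Delta=\emptyset$ and that $D\cap Y_0$ consists of finitely many points of the following two kinds.
\begin{itemize}
\item {\it Nodes.} Locally $Y_t=mE_t$, where $E_t$ is a smooth curve transverse to $\Sigma$ and meeting $D_t$.
\item {\it Crossings.} In coordinates depending on $t$, we have $D_t=\{x=0,\ z=t\}$, and $Y_t$ is a fixed monomial scheme supported on $\Sigma$.
\end{itemize}
Let $X_t=Y_t\cup mD_t$ for $t\ne0$, and let $X_0$ be the flat limit. Let $H$ and $H_D$ be the heights of $Y_0$ and $mD$. At a node, $X_0$ has height $\max\{H,H_D\}$. At a crossing, the ideal of $X_t$ is generated by the elements $Mz^{H(M)}(z-t)^{H_D(M)}$, so $X_0$ has height $H+H_D$. For reduced lines this is the embedded point used by Hartshorne and Hirschowitz \cite{hh}.

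Fix $1\le j\le m$. Let $D^\sharp$ be the scheme with ideal $\I_D^m+z^{m-j}\I_D^{j-1}$, and put
$$T=(Y_0\cap\Sigma)\cup jD\cup m\Delta\subset\Sigma,\qquad X'=\Res X_0\cup D^\sharp.$$
In the definition of $T$, the multiples are taken inside $\Sigma$.

\begin{lemma}\label{diff}
For general $t$ we have $\chi(X_t,k)=\chi_\Sigma(T,k)+\chi(X',k-\sigma)$. If $h_\Sigma(T,k)=0$, then $h(X_t,k)\le h(X',k-\sigma)$.
\end{lemma}

\begin{proof}
Suppose first that $Y_t=\emptyset$, and let $S_i=\mathrm{Sym}^iN^*_{D/\Sigma}$. The sheaf $\O_{mD}$ is filtered by the $S_i(-l\sigma)$ with $i+l<m$. The sheaf $\O_{D^\sharp}$ has the same factors, except those with $i<j$ and $i+l=m-1$. Hence
$$\chi(\O_{mD}(k))-\chi(\O_{D^\sharp}(k-\sigma))=\sum_{i<j}\chi(S_i(k))+\deg\Delta\sum_{j\le i<m}(m-i)\,\mathrm{rk}\,S_i=\chi(\O_T(k)).$$

In general, each of $\chi(\O_{X_0})$, $\chi(\O_T)$, $\chi(\O_{X'})$, suitably twisted, is the sum of the contributions of $Y_0$ and $D$ and of local corrections. There is one correction for each monomial with $H>0$ and $H_D>0$. Let $\iota$ be $1$ if the monomial is nonzero on $jD$, and $0$ otherwise, so that $D^\sharp$ has height $H_D-\iota$. At a node $H=\infty$, and the three corrections are $-H_D$, $-\iota$, $-(H_D-\iota)$. At a crossing they are $0$, $-\iota$, $\iota$. In both cases the first is the sum of the other two. This proves the equality.

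Now let $F_t$ be a family of forms of degree $k$ vanishing on $X_t$. Suppose that $F_t|_\Sigma=t^af+O(t^{a+1})$ with $f\ne0$ and $a\le m-j$. Then $f$ vanishes on $Y_0\cap\Sigma$ and on $m\Delta$, by passing to the limit. The derivatives of $F_t$ of order $i<j$ vanish to order $m-i$ along $D_t$, so they are $O(t^{m-i})$ on $D$. As $m-i>a$, the form $f$ vanishes on $jD$, and hence on $T$. This contradicts $h_\Sigma(T,k)=0$. Therefore
\begin{equation}\label{order}
F_t|_\Sigma\equiv0\pmod{t^{m-j+1}}.
\end{equation}
In particular $F_0=zG$, and $G$ vanishes on $\Res X_0$.

Near a general point of $D$ choose coordinates with $D_t=\{x=0,\ z=t\}$. For $|\alpha|<m$, the coefficient of $x^\alpha$ in $F_t$ is $(z-t)^{m-|\alpha|}g_\alpha(y,z,t)$. If $|\alpha|\ge j$, then \eqref{order} gives $g_\alpha(y,0,0)=0$. So the coefficient of $x^\alpha$ in $G$ is divisible by $z^{m-|\alpha|}$ when $|\alpha|\ge j$, and by $z^{m-1-|\alpha|}$ otherwise. Since $D^\sharp$ has no embedded points, $G$ vanishes on it. Thus the limit of $H^0(\I_{X_t}(k))$ is contained in $zH^0(\I_{X'}(k-\sigma))$.
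\end{proof}

\section{The descent}

We will work with irreducible flat families of schemes $X=mC\cup Y$, together with an integer $k$. We call them {\it configurations of level $k$}, and $X$ always denotes a general member. Here $C$ is a general BN curve of some degree $d$ and genus $g$, with some ordered {\it marked points} in $C\cap\Sigma$. These data form an irreducible family by the uniform position theorem. The scheme $Y$ consists of {\it pieces} left over from earlier applications of Lemma \ref{diff}. The pieces depend on the marked curve and on further general choices, and they follow any small deformation of the marked curve. Set
$$\vartheta=\vartheta(X)=\frac{r!\,\mu d}{k^n},$$
and call $X$ {\it moderate} if $1/3\le\vartheta\le5/2$.

\begin{prop}\label{descent}
There is a class of configurations, containing $mC$ at every level, and there is $\eta>0$, such that the following holds for each moderate $X$ in the class of level $k\gg0$.
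\begin{itemize}
\item[(i)] $\chi(X,k)=(1-\vartheta)k^r/r!+O(k^n)$.
\item[(ii)] $\I_{X\cap\Sigma/\Sigma}(k)$ has no higher cohomology, and $\chi_\Sigma(X\cap\Sigma,k)\ge\eta k^n$.
\item[(iii)] $\Res X$ is in the class, at level $k-\sigma$. Moreover $\Res^{3m}X=mC\sqcup Y'$ with $\reg Y'=o(k)$.
\item[(iv)] There is $X'$ in the class, of level $k-\sigma$, with
$$\chi(X',k-\sigma)=\chi(X,k),\qquad h(X,k)\le h(X',k-\sigma),\qquad\vartheta(X')=\vartheta+O(1/k).$$
\item[(v)] If $X=mC$ and $1/2\le\vartheta\le2$, a bounded number of applications of (iv) leads to $X''\sqcup P$. Here $X''$ is in the class, and $P$ is a set of general points of $\Sigma$, independent of $X''$, with $\sqrt k\le|P|=O(k)$.
\end{itemize}
\end{prop}

The class is generated from the schemes $mC$ by three operations on moderate configurations of large level: residuation, the {\it step} (iv), and the deletion of $P$ in (v). The {\it age} of a piece is the number of steps and residuations it has undergone.

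A step has the following form. We take a general BN curve $C'$ of degree $d'$ and genus $g'$ and attach the old pieces at points of $C'\cap\Sigma$. At other points of $C'\cap\Sigma$ we attach new curves, some of which are declared {\it slow}. After a small deformation, the new curves form with $C'$ a BN curve of degree $d$ and genus $g$. Its $m$-th multiple, together with the old pieces, is then a flat limit of $X$. We apply Lemma \ref{diff} with $D$ the union of the slow curves, and obtain $T$ and $X'$. To prove (iv), we must choose the new curves, of total degree $O(k^{n-1})$, so that
\begin{equation}\label{goal}
\chi_\Sigma(T,k)=0\quad\hbox{and}\quad h_\Sigma(T,k)=0.
\end{equation}
We do this here for $r\ge4$, and in Section \ref{space} for $r=3$.

\begin{proof}[Proof of Proposition \ref{descent} for $r\ge4$]
We use $j=1$ in Lemma \ref{diff}, and new curves in $\Sigma$ of the following types.
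\begin{itemize}
\item[$R_a$:] For $1\le a\le r+3$, a smooth rational curve of degree $r$ through $a$ marked points. It is the projection, from a fixed point outside $\Sigma$, of a general rational normal curve through general lifts of these points.
\item[$A$:] Four general lines, each through one marked point. Three of them are slow.
\item[$B$:] Two lines $L,L'$ joining two marked points to a general point $q\in\Sigma$, and a general conic through a third marked point. The line $L$ and the conic are slow.
\end{itemize}
As $\dim\Sigma\ge3$, these curves miss the old pieces, and they meet each other only at the points $q$.

Let $D$ be a slow curve through the marked point $p$, and let $p(t)$ move away from $p$ along $C'$ with nonzero velocity. We deform $D$ by projectivities that fix a general hyperplane $\Pi$ pointwise and send $p$ to $p(t)$. Then $\Delta=D\cap\Pi$.

In type $B$ the point $q$ is a crossing. Indeed, take for $x$ the equations of the plane $\langle L,p(t)\rangle$, all but one of them vanishing on $\langle L,L',p(t)\rangle$. Take $y$ vanishing on $L'$, and multiply $z$ by a unit. The height at $q$ is $2m$ on the monomial $1$ and smaller on the others. So a piece of type $B$ and age $2m-1$ is the reduced point $q$, and all pieces of age $2m$ are empty. This gives (iii). Each step will create $O(k^{n-1})$ pieces, which gives (i). Only $O(k)$ of them will have type $A$ or $B$.

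\smallskip
{\it The available room.} Write the degree of the one-dimensional part of $X\cap\Sigma$ as $\varphi k^{n-1}/n!$. Then
\begin{equation}\label{room}
\chi_\Sigma(X\cap\Sigma,k)=\big(1-\vartheta/r-\varphi+o(1)\big)k^n/n!,
\end{equation}
and the analogous formula holds for $T$. We claim that, throughout the class,
\begin{equation}\label{inv}
\varphi\le\Big(1-\frac1{2m}\Big)\Big(1-\frac\vartheta r\Big).
\end{equation}
For $mC$ we have $\varphi=0$, and for a trace $T$ satisfying \eqref{goal} we have $\varphi=1-\vartheta/r+o(1)$. The $i$-th multiple of a curve in $\Sigma$ has generic length $\binom{i+r-3}{r-2}$. Lowering $i\le m$ by one multiplies this by at most $1-1/m$. Types $A$ and $B$ contribute $o(1)$ to $\varphi$. So \eqref{inv} is preserved by steps and by residuation. The inequality in (ii) follows.

\smallskip
{\it Choice of the new curves.} Each new piece lowers $\chi_\Sigma(T,k)$, starting from $\chi_\Sigma(X\cap\Sigma,k)$, by an amount that we call its weight. This takes into account the points lost by $C'\cap\Sigma$. The weights are linear functions of $k$ with positive leading coefficient. A slow curve of degree $e$ contributes
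$$(ke+1)-m+e(\mu-m)-e\mu=ke+1-m(e+1),$$
and the point $q$ contributes $-m$. Apart from their one line that is not slow, $A$ and $B$ thus have weights $3k+3-6m$ and $3k+2-6m$. Hence, if $A$ has weight $\omega$, then $B$ has weight $\omega-1$.

Add pieces $R_a$ one at a time, always taking $a$ as large as possible subject to $g'=g-\sum(a-1)\ge0$. Continue as long as the remaining Euler characteristic $\Omega$ stays at least $3\omega^2$. The number $x$ of these pieces has order $k^{n-1}\ge k^2$, and $\Omega=3\omega^2+O(k)$. Write $\Omega=y\omega-y'$ with $\omega\le y'<2\omega$. Then $y'\le y=O(k)$. Adding $y-y'$ pieces of type $A$ and $y'$ of type $B$ gives $\chi_\Sigma(T,k)=0$.

Either $g'=0$, or all the $R_a$ have $a=r+3$. In the second case
$$\rho(d',g')=\rho(d,g)+rx-4(r+1)y.$$
In both cases $\rho(d',g')\ge k$. So $C'$ exists. By Lemmas \ref{points}(ii) and \ref{glue2}, it forms a BN curve with the new curves for $t\ne0$. The $y'$ points $q$ of the first step give (v), after $2m-1$ steps.

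\smallskip
{\it Cohomology of the traces.} Specialize $C'$ to a standard curve, with the marked points on distinct branches. As $\rho(d',g')\ge k$, we can leave $u$ lines unmarked. The marked points are still general in $\Sigma$, so the traces of the pieces are still general. They miss the other points of the section, because each of their curves is general among those through at most one point of a given branch.

The trace is now $Z\sqcup mP_0$, where $P_0$ is the section of the unmarked branches. The scheme $Z$ is the union of the following three parts.
\begin{itemize}
\item The traces of the pieces $R_a$. As $\varphi\le1-\frac1{3r}+o(1)$, Lemma \ref{transl} bounds their regularity by $(1-\eta')k$ for some fixed $\eta'>0$.
\item The traces of the $O(k)$ pieces of types $A$ and $B$. Their regularity is $o(k)$ by Lemma \ref{transl}, applied after adding a general line to each finite one.
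\item The $m$-fold points on $C_0$ and on the marked branches. Their regularity is $o(k)$ by Lemmas \ref{points}(iii) and \ref{window}.
\end{itemize}
By \eqref{sid}, the union of $Z$ and a general $(s+1)$-fold point is $k$-regular. Thus $\I_{Z/\Sigma}(k)$ has no higher cohomology, and its sections separate $s$-jets at a general point. Given $C_0$, the set $P_0$ is a general union of clusters and single points, independent of $Z$, and $|P_0|$ has order $k^n$. Lemma \ref{exact} and semicontinuity give $h_\Sigma(T,k)=0$. This proves (iv).

The same argument applies to $X\cap\Sigma$. Here the Euler characteristic is large, so Lemma \ref{window} suffices and no unmarked lines are needed. This proves (ii).
\end{proof}

\section{Proofs of main theorems}

In this section $r\ge3$ is arbitrary, and we use Proposition \ref{descent}. Its proof for $r=3$, given in the next section, does not depend on what follows.

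\begin{lemma}\label{large}
There is $N$ such that $h(X,k)\le\max\{0,\chi(X,k)\}$ for every configuration $X$ in the class with $k\gg0$, $1/2\le\vartheta\le2$ and $|\chi(X,k)|\ge N$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{descent}(iv) as long as $1/2\le\vartheta\le2$. The Euler characteristic is constant, so by (i) the level stays at least $N^{1/r}$. For $N$ large we therefore reach a moderate configuration of large level with $\vartheta\notin[1/2,2]$. It suffices to prove the inequality for this configuration, which we call $X$ again.

If $\vartheta>2$, then $h(X,k)\le h(mC,k)=0$ by Proposition \ref{asym}. If $\vartheta<1/2$, then $\Res^{3m}X$ is $(k-3m\sigma)$-regular by Proposition \ref{asym}, (iii) and \eqref{sid}. By (ii) and \eqref{res}, the sheaf $\I_X(k)$ has no higher cohomology. So $h(X,k)=\chi(X,k)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $d\gg0$ and $k\ge1$, and put $\chi=\chi(mC,k)$. By Proposition \ref{asym}, the restriction map is injective if $\vartheta>2$, and $\I_{mC}(k)$ has no higher cohomology if $\vartheta<1/2$. So assume $1/2\le\vartheta\le2$.

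By Proposition \ref{descent}(ii), the finite scheme $mC\cap\Sigma$ imposes independent conditions in degree $k$, hence in all higher degrees. Then \eqref{res} and Serre vanishing give $H^2(\I_{mC}(k))=0$. The groups $H^i$ with $i\ge3$ vanish as well. So it suffices to prove that
\begin{equation}\label{final}
h(mC,k)\le\max\{0,\chi\}.
\end{equation}
If $|\chi|\ge N$, this is Lemma \ref{large}.

Suppose that $|\chi|<N$, so that $\vartheta=1+o(1)$. Take $X''\sqcup P$ as in Proposition \ref{descent}(v), of level $l=k-O(1)$. Then $\chi(X'',l)=\chi+|P|\ge N$, while (ii) gives
$$\chi(\Res X'',l-\sigma)\le\chi+|P|-\eta l^n\le-N.$$
By Lemma \ref{large}, the space $V=H^0(\I_{X''}(l))$ has dimension at most $\chi+|P|$, and $h(\Res X'',l-\sigma)=0$. The second statement says that no nonzero element of $V$ vanishes on $\Sigma$. So each general point of $\Sigma$ lowers the dimension by one, until it reaches zero. Hence $h(mC,k)\le\dim V(-P)\le\max\{0,\chi\}$, which is \eqref{final}.
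\end{proof}

\begin{proof}[Proof of Theorem \ref{hilb}]
The previous proof gives the formula when $\vartheta\le2$, and $(I_C^{(m)})_k=0$ when $\vartheta>2$. From $g\le(r+1)d/r$ we get $\Phi(k)\ge\mu d(k-20m/9)$, so $\Phi(k)\ge5\mu dk/9$ for $k\ge5m$. If $\vartheta>2$, this is at least $\frac{10}9k^r/r!$. Hence it exceeds $\binom{k+r}{r}$ for large $k$, and it does so for bounded $k$ because $d\gg0$. So the formula holds for all $k\ge5m$.

For $k$ within a bounded distance of $\alpha$ we have $\vartheta=1+o(1)$, so $H^2(\I_{mC}(k))=0$. Moreover $H^1(\I_{mC}(\alpha))=0$ and $h^1(\I_{mC}(\alpha-1))=\Phi(\alpha-1)-\binom{\alpha-1+r}{r}$. This gives the regularity.
\end{proof}

\section{Space curves}\label{space}

It remains to prove Proposition \ref{descent} for $r=3$. Now curves on $\Sigma\cong\P^1\times\P^1$ cross each other, and a step removes only $O(k)$ from the degree. We therefore need different pieces.

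Let $D\subset\Sigma$ be a smooth curve of bidegree $(1,e-1)$. It has degree $e$, and $N_{D/\Sigma}=\O_{\P^1}(2e-2)$. Such curves pass through $2e-1$ general points. Suppose that $D$ meets a curve $C'$ transverse to $\Sigma$ in a set $\Gamma$ of at most $2e-1$ points. The deformations of $D$ that stay attached to $C'$ are governed by an extension of $\O_D(2)$ by $N_{D/\Sigma}(-\Gamma)$. Both bundles have $H^1=0$. So $D$ can leave $\Sigma$ with any normal velocity in $H^0(\O_D(2))$, while staying attached.

Suppose now that $D$ meets transversally another curve $\{y=z=0\}$, along which a piece is defined by monomials in $y,z$. If the velocity is nonzero at this point, it is a crossing: translate $x$ and multiply $z$ by a unit. The ideal of the limit there is the product of the two ideals.

Put $\beta=10m^3$. The next lemma replaces the point $q$ of type $B$.

\begin{lemma}\label{triple}
The $m$-th multiple of three general rational curves of degree $\beta+1$ has a flat limit $W$ with the following properties. It is supported on three smooth curves $R_i\subset\Sigma$ of bidegree $(1,\beta)$, it agrees with $\bigcup mR_i$ outside a finite set, and $\Res^{3m-1}W$ is a reduced point.
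\end{lemma}

\begin{proof}
Take general curves $R_1,R_2,R_3$ through a point $q$, so that $R_1\cap R_2\cap R_3=\{q\}$. Let $\ell$ be a line through $q$ transverse to $\Sigma$. Move the $R_i$ by projectivities so that they become disjoint and meet $\ell$ at three distinct points tending to $q$. Let $W$ be the limit of their $m$-th multiples.

Then $W$ contains the subscheme of length $3m$ of $\ell$ at $q$, so $q\in\Res^{3m-1}W$. On the other hand $\I_W\supset\prod\I_{R_i}^m\supset z^{3m-1}\I_{R_i}$ for each $i$. So $\Res^{3m-1}W\subset R_1\cap R_2\cap R_3$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{descent} for $r=3$]
Fix $W$, and then a small $\varepsilon>0$. The constants in $O(\varepsilon)$ and $O(\varepsilon k)$ do not depend on $\varepsilon$, and $k$ is large in terms of $\varepsilon$. We use $j=m-1$ in Lemma \ref{diff}. Put $y=\lceil\varepsilon k\rceil$. The new curves of a step are the following, general subject to the stated incidences.
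\begin{itemize}
\item Three {\it long} curves $D,D',D''\subset\Sigma$. The first has bidegree $(1,e-1)$ with $3\mid e$, and passes through $\gamma+1$ marked points. The others have bidegree $(1,y-1)$ and pass through one marked point each. Only $D'$ is slow.
\item $\nu\le\varepsilon k$ curves of bidegree $(1,\beta)$, each through one marked point, with $3\mid\nu$.
\item {\it Teeth}, transverse to $\Sigma$ and attached at one point each. These are $y_1$ lines attached to $D'$, $y-y_1$ lines attached to $D''$, and $\lceil\sqrt k\rceil$ triples of rational curves of degree $\beta+1$ attached to $D''$.
\end{itemize}
The integers $\gamma,e,\nu,y_1$ are chosen below.

A curve of $\Sigma$ of age $i\le m$ has height at most $m-i$. So at age $2m$ it has disappeared, together with all its crossings. The curves $D'$ and $D''$ carry at most $2y-1$ points of attachment, which are therefore general in $\Sigma$. Hence teeth of age at least $2m$ are general curves in $\P^3$, independent of the rest of the configuration. At each step we also move all such teeth into $\Sigma$. The lines become general lines of bidegree $(0,1)$, and each triple becomes a general translate of $W$ by an automorphism of $\Sigma$ preserving the rulings. Their age is then counted anew.

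We bring the curves and the copies of $W$ into $\Sigma$ one at a time, with general velocities, carrying attached teeth along by projectivities. The curve $D'$ comes last, and we apply Lemma \ref{diff} to it.

Everything supported on $\Sigma$ disappears by age $3m$. The teeth present at any time come from at most $2m+1$ steps, whose levels are within a bounded factor of $k$, because the configurations are moderate. So there are $O(\varepsilon k)$ teeth. This gives (i), and (iii) follows from Lemma \ref{transl}. Since $3m-1\ge2m$, Lemma \ref{triple} shows that the triples of the first step become independent general points after $5m-1$ steps. This gives (v).

\smallskip
{\it The available room.} We call {\it short} the curves of bidegree $(1,\beta)$ or $(0,1)$ of age less than $3m$, including those in the copies of $W$. There are $O(\varepsilon k)$ of them, and there are at most $9m$ long curves of age less than $3m$.

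Let $\varphi k$ be the degree of the divisorial part of a trace. Removing this divisor, we can write the twisted ideal sheaf of the trace as $\I_Z(a,b)$, with $Z$ finite and
$$a=(1+O(\varepsilon))k,\qquad b=(1-\varphi+O(\varepsilon))k,\qquad\deg Z=(\vartheta/3+O(\varepsilon))k^2.$$
The components of $Z$ have bounded length, and those at crossings have length at most $m^2$. So the Euler characteristic of the trace is $(1-\vartheta/3-\varphi+O(\varepsilon))k^2$.

The multiplicities of the curves $D$ drop by one at each step or residuation, and all other curves contribute $O(\varepsilon)$ to $\varphi$. As $1-\vartheta/3\ge1/6$, inequality \eqref{inv} follows as before for $\varepsilon$ small. So does the inequality in (ii).

\smallskip
{\it Choice of the new curves.} Put
$$e_0=(1-\vartheta/3-\varphi)k/m\ge k/12m^2,\qquad\gamma=\min\{g,\lfloor3e_0/2\rfloor\},\qquad g'=g-\gamma.$$
Crossings created in the present step contribute nothing to $Z$. The point of attachment of a new tooth contributes $0$ to $\deg Z$ if it lies on $D''$, and $1$ if it lies on $D'$. Since $2\mu=m(m+1)$, we find
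$$\chi_\Sigma(T,k)=(a_0-m\nu)\big(b_0-m(e+\beta\nu)\big)-Q_0+m(m+1)e+c_0\nu-y_1.$$
Here $a_0,b_0,Q_0,c_0$ do not depend on $e,\nu,y_1$, the number $c_0$ is bounded, and $Q_0=(\vartheta/3+O(\varepsilon))k^2$. Setting $A_\nu=a_0-m-1-m\nu$, we can rewrite this as
\begin{equation}\label{num}
\chi_\Sigma(T,k)=A_\nu\big(f(\nu)-m(e+\beta\nu)\big)-y_1,\qquad f(\nu)=b_1-Q_1/A_\nu,
\end{equation}
for real numbers $b_1=b_0+O(1)$ and $Q_1=Q_0+O(k)$.

On $[0,\varepsilon k]$, the function $|f''|$ lies between two positive constant multiples of $1/k$. We use van der Corput's estimate \cite[Thm.~5.9]{ti}: if $|\psi''|$ has order $\lambda$ on an interval of length $L\ge1$, then the sum of $\exp(2\pi i\psi)$ over its integers is $O(L\lambda^{1/2}+\lambda^{-1/2})$. For each fixed integer $l\ne0$ it gives
$$\sum_{0\le\nu\le\varepsilon k,\ 3\mid\nu}\exp\big(2\pi il f(\nu)/3m\big)=O(\sqrt k).$$
By Weyl's criterion, these values $f(\nu)$ become equidistributed modulo $3m$ as $k\to\infty$. So there are multiples $\nu,e$ of $3$, with $0\le\nu\le\varepsilon k$, such that
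$$0\le f(\nu)-m(e+\beta\nu)\le\varepsilon.$$
As $A_\nu\le k$, formula \eqref{num} gives $\chi_\Sigma(T,k)=0$ for some integer $0\le y_1\le y$.

Both $e$ and $d-d'$ equal $e_0+O(\varepsilon k)$. For $\varepsilon$ small we thus have $y\le e\le k$ and $\gamma\le5e/3$. Also, either $g'=0$ or
$$\rho(d',g')=\rho(d,g)+e_0/2+O(\varepsilon k)>0.$$
So $C'$ and $D$ exist. Move the new curves off $\Sigma$, and regard $D'$ and $D''$ with their teeth as trees. Lemmas \ref{points}(ii) and \ref{glue2} show that they all form a BN curve with $C'$.

\smallskip
{\it Cohomology of the traces.} For both $T$ and $X\cap\Sigma$ we have $b\ge k/10$. Write $Z=Z_1\sqcup mP_0$, where $P_0$ is the set of unmarked points of $\Sigma$ on the BN curve. By Lemma \ref{points}(ii), $P_0$ is general and independent of $Z_1$, and $|P_0|$ has order $k^2$. Let $Z_2$ be the union of $Z_1$ and a general $(s+1)$-fold point. By Lemma \ref{exact}, applied in a chart $\mathbb A^2\subset\Sigma$, both (ii) and \eqref{goal} follow once we show that
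$$H^1(\I_{Z_2}(a,b))=0.$$

Take residuals with respect to all the short curves, each a bounded number of times, until no component of $Z_2$ is left on them. This lowers $a$ and $b$ by $O(\varepsilon k)$. On a curve of bidegree $(1,\beta)$, the trace of $Z_2$ has length at most $9m^3k+O(\varepsilon k)$, while the line bundle has degree at least $10m^3k-O(\varepsilon k)$. On a line of bidegree $(0,1)$, the corresponding numbers are $O(\varepsilon k)$ and $k-O(\varepsilon k)$. So none of these traces contributes to $H^1$.

Apart from $O(\sqrt k)$ points, what is left is contained in $2m$-fold points supported on the following sets:
\begin{itemize}
\item the marked points;
\item the points of $\Sigma$ on the teeth that are lines;
\item the divisor $\Delta\subset D'$;
\item the intersections of two long curves.
\end{itemize}
The first two sets are general in $\Sigma$, and $\Delta$ is a general divisor on $D'$. Of two long curves, one of largest degree cuts a general divisor on the other, because $H^1(\O_\Sigma(0,i))=0$ for $i\ge0$. Any $y$ general points of a general long curve are general in $\Sigma$.

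So the four kinds of points split into boundedly many sets, each consisting of $O(k)$ general points. By Lemma \ref{window}, applied with multiplicity $2m$, and by \eqref{sid}, what is left of $Z_2$ imposes independent conditions on polynomials of degree $O(\sqrt k)$. The remaining bidegree has both entries of order $k$, so the required vanishing follows.
\end{proof}

\end{document}
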